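# Dynamic Panel Regression with Interactive Fixed Effects: Inference without Incidental Parameter Bias under Dependence of Unknown Form

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an estimator for linear panel regressions with interactive fixed effects that is $\sqrt{NT}$-consistent, asymptotically normal and correctly centered. Regressors may respond to the past shocks of every unit. Errors may be heteroscedastic and weakly correlated across units, with no known ordering and no sparsity. The panel dimensions may diverge at any relative rate, and the factors need only dominate the noise. Serially correlated errors are also covered, under a corresponding exogeneity condition. In standard designs the estimator has the variance of bias-corrected least squares. We also prove that, under cross-sectional correlation of unknown form, no uniformly valid bias correction of least squares exists. The proof gives a variance bound for all correctly centered estimators in a Gaussian class, and the new estimator attains it.

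## 1 Introduction

This paper concerns inference on $\beta^0$ in the regression
$$Y_{it}=X_{it}'\beta^0+\lambda_i'f_t+e_{it},\qquad i=1,\dots,N,\quad t=1,\dots,T.$$
The loadings $\lambda_i$ and factors $f_t$ are unobserved and may be related to the regressors in any way. Holtz-Eakin, Newey, and Rosen (1988) studied this model for short panels, and Pesaran (2006) for large ones.

Our starting points are Bai (2009) and Moon and Weidner (2017, hereafter MW). Both analyze least squares (LS) with strong factors and $N/T\to\kappa^2\in(0,\infty)$. The LS limit distribution has three bias terms. One comes from feedback, as in Nickell (1981), and the other two from the cross-sectional and serial covariance of the errors. MW estimate all three, assuming errors that are independent across units and periods given the common shocks. Bai allows correlated errors but requires strict exogeneity, and his bias formula involves the unknown $N\times N$ error covariance matrix. Yet panels of regions, countries or firms typically have both dynamics and correlation that a few factors do not absorb.

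We obtain three results for such panels.

1. **All three biases can be avoided.** We give an estimator with a centered normal limit and a consistent standard error, without modeling the feedback or the cross-sectional covariance (Theorem 4.2). For martingale difference errors there is no condition on $N/T$.
2. **In standard designs this costs nothing asymptotically.** The estimator is equivalent to an infeasible one that observes the idiosyncratic part of the regressors and faces no interactive effects (Theorem 4.3).
3. **Correcting LS cannot achieve the same.** Correlations of order $1/N$ between units shift the LS limit by an amount that no procedure can estimate consistently. Some of the variation that LS uses must be given up, and in a Gaussian class we determine exactly how much (Theorem 5.1 and Corollary 5.2).

The estimator builds instruments sequentially. Each block of regressors is projected off the accumulated cross-products of earlier instruments and factor proxies. This keeps the instruments predetermined and makes them nearly orthogonal to the entire factor path, even though that path is unobserved and may be impossible to forecast. The loadings are then estimated from periods that come after all the instruments.

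Several ingredients have precedents. Using later periods to remove individual effects goes back to Arellano and Bover (1995), and Kuersteiner and Prucha (2020) extend it to interactive effects in short panels. Deshpande, Mackey, Syrgkanis, and Taddy (2018) construct predictable debiasing weights recursively for regressions with observed covariates. Our projection rule uses the geometry of Blackwell's (1956) approachability argument. Our standard error aggregates over the cross-section first, as in Driscoll and Kraay (1998).

Other routes to centered inference use more structure. Bai and Liao (2017) assume a sparse error covariance matrix. Norkutė, Sarafidis, Yamagata, and Cui (2021) and Cui, Norkutė, Sarafidis, and Yamagata (2022) obtain instruments by removing factors from strictly exogenous regressors, and the optional matrix $A_X$ below follows their idea. The moment estimator of Juodis and Sarafidis (2022) and the likelihood estimator of Bai (2024) avoid incidental parameter bias with units that are independent given the common shocks. For recent resampling methods, see Higgins (2026) and the preprint arXiv:2612.35935. Armstrong, Weidner, and Zeleneev (2025) give bias-aware intervals under strict exogeneity that allow factors as weak as the noise. We exclude that case, in which Zhu (2019) shows that valid intervals cannot match the usual strong-factor ones.

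Section 2 sets out the model, Section 3 the estimator and Section 4 its distribution. Section 5 gives the lower bound, and Section 6 treats testing and endogenous regressors. Proofs are in the appendix.

As for notation, $\|\cdot\|$ is the Euclidean or spectral norm, $\|\cdot\|_F$ is the Frobenius norm, and $\langle A,B\rangle={\rm Tr}(A'B)$. The $i$th largest singular value of $A$ is $\sigma_i(A)$. The projector on its column space is $P_A$, and $M_A=\mathbb I-P_A$. Constants $c,C>0$ do not depend on $(N,T)$. All limits are taken as $N,T\to\infty$, and "wpa1" abbreviates "with probability approaching one".

## 2 Model and Assumptions

Stack the units to obtain
$$Y_t=X_t\beta^0+\lambda f_t+e_t.\tag{1}$$
Here $X_t$ is $N\times K$ with columns $X_{kt}$, and $\lambda$ is $N\times R$. The integers $K,R\ge1$ are fixed. We write $Y$, $X_k$, $e$ for the $N\times T$ matrices, $f$ for the $T\times R$ matrix of factors, and $\alpha\cdot X=\sum_k\alpha_kX_k$. The distribution of the data may change with $(N,T)$.

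The procedure uses integers $L,m\ge1$ and $q\ge0$, which may depend on $(N,T)$, and a fixed integer $r\ge0$. The *opening segment* is $I_0=\{1,\dots,L\}$ and the *closing segment* is $I_*=\{T-L+1,\dots,T\}$. Between them lie the *blocks*
$$I_j=\{L+j(m+q)-m+1,\dots,L+j(m+q)\},\qquad j=1,\dots,J=\Big\lfloor\frac{T-2L-q}{m+q}\Big\rfloor .$$
Consecutive sets are separated by at least $q$ periods. Let $\mathcal I=I_1\cup\dots\cup I_J$. A subscript $[0]$, $[j]$ or $[*]$ restricts a matrix to the corresponding periods.

**Assumption 1 (Errors and Exogeneity).** There are a filtration $(\mathcal F_t)_{t\in\mathbb Z}$ and constants $\psi_\ell\ge0$ with $\sum_{\ell=0}^q\psi_\ell\le C$ such that:

(i) $\lambda$ is $\mathcal F_{-q}$-measurable, $(X_t,f_t)$ is $\mathcal F_{t-q-1}$-measurable, and $e_t$ is integrable and $\mathcal F_t$-measurable.

(ii) For $0\le\ell\le q$, the vectors $e_{t,\ell}=\mathbb E(e_t|\mathcal F_{t-\ell})-\mathbb E(e_t|\mathcal F_{t-\ell-1})$ satisfy
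$$\mathbb E[(a'e_{t,\ell})^4\mid\mathcal F_{t-\ell-1}]\le\psi_\ell^4\|a\|^4\quad\text{for all }a\in\mathbb R^N.$$

(iii) The vectors $\bar e_t=\mathbb E(e_t|\mathcal F_{t-q-1})$ satisfy $\sum_{t=1}^T\mathbb E\|\bar e_t\|^2\to0$.

(iv) $\mathbb E\|X_t\|^4\le CN^2$ and $\mathbb E\|f_t\|^4\le C$.

**Assumption 2 (Factor Strength and Segment Lengths).** For a nonrandom sequence $\nu\to\infty$:

(i) $\lambda'\lambda\ge\nu\,\mathbb I_R$, $\ f_{[0]}'f_{[0]}\ge cL\,\mathbb I_R$ and $f_{[*]}'f_{[*]}\ge cL\,\mathbb I_R$, wpa1.

(ii) $\|e_{[0]}\|^2+\|e_{[*]}\|^2=o_p(\nu L)$.

(iii) $L\le T/3$ and $q\le m=o(\min(L,\nu))$.

**Assumption 3 (Non-collinearity).** Let $d=R+r+KR(K+1)$. Wpa1, every unit vector $\alpha\in\mathbb R^K$ satisfies
$$\sum_{i>2R}\sigma_i^2\big((\alpha\cdot X)_{[0]}\big)\ge cNL,\qquad\sum_{j=1}^J\sum_{i>d}\sigma_i^2\big((\alpha\cdot X)_{[j]}\big)\ge cNT.$$

### Examples of DGPs

**Example 1 (Predetermined regressors).** With $q=0$, Assumption 1(ii) and (iii) hold if
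$$\mathbb E(e_t|\mathcal F_{t-1})=0,\qquad\mathbb E[(a'e_t)^4|\mathcal F_{t-1}]\le C\|a\|^4.\tag{2}$$
The covariance matrix $\Sigma_t=\mathbb E(e_te_t'|\mathcal F_{t-1})$ then has bounded eigenvalues. It may be dense, random and time-varying. Subject to the moment bound, $X_t$ may be any function of the history of the whole panel. The filtration may contain the entire factor path, or the factors may themselves respond to past errors.

**Example 2 (Correlation in both dimensions).** Let $e_t=\sum_{\ell\ge0}\Psi_\ell\eta_{t-\ell}$, with nonrandom $N\times N$ matrices satisfying $\|\Psi_\ell\|\le C\rho^\ell$ for some $\rho<1$. Let the $\eta_{it}$ be independent, with mean zero and bounded fourth moments, and independent of $(X,\lambda,f)$. Take $\mathcal F_t=\sigma(X,\lambda,f,\eta_s:s\le t)$. Then $e_{t,\ell}=\Psi_\ell\eta_{t-\ell}$, and the sum in (iii) is $O(NT\rho^{2q})$. So any $q$ with $q/\log(NT)\to\infty$ works. With strong factors, this is compatible with Assumption 2(iii) whenever $\log(NT)=o(\min(N,T))$.

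### Remarks on the Assumptions

(1) Assumption 1 uses the martingale decomposition of Hannan (1973). Its moment bound is conditional on the past, whereas MW's is conditional on the common shocks only.

(2) Strong factors correspond to $\nu=cN$. Assumption 2(ii) is then automatic, by Lemma A.1(c). For $q=0$ one may take $L=\lfloor T^{2/3}\rfloor$ and $m=\lfloor\min(N,T)^{1/3}\rfloor$, whatever the ratio $N/T$.

(3) Much weaker factors are allowed. Suppose that the squared norms in Assumption 2(ii) are $O_p(N+L)$, as they are for independent errors with bounded fourth moments (Latała, 2005). For $q=0$, admissible sequences $L=o(T)$ and $m\to\infty$ then exist as soon as $\nu T/(N+T)\to\infty$.

(4) Assumption 2(i) requires every factor to be active in both end segments. This is stronger than a full-sample rank condition.

(5) Assumption 3 is a blockwise form of MW's condition on high-rank regressors. It excludes low-rank regressors, and Theorem 5.1(ii) shows that some such exclusion is necessary.

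(6) As in MW, $R$ is treated as known. Any $\widehat R$ that equals $R$ wpa1 may be substituted.

## 3 Estimator and Consistency

**Step 1 (Opening segment).** Compute the LS estimator with $R$ factors from the periods in $I_0$, and call its slope $\widetilde\beta$. Let $A$ be an $N\times R$ matrix with orthonormal columns whose span contains the fitted loadings. Let $A_X$ contain the $r$ leading left singular vectors of $(X_{1[0]},\dots,X_{K[0]})$. It is omitted if $r=0$.

**Step 2 (Instruments).** Define the factor proxies $p_t={\rm vec}[A'(Y_t,X_t)]\in\mathbb R^{R(K+1)}$. Start from $\mathcal S_0=0$. For $j=1,\dots,J$, set
$$M_j=M_{(A,\,A_X,\,\mathcal S_{j-1})},\qquad Z_t=M_jX_t\ \ (t\in I_j),\qquad\mathcal S_j=\mathcal S_{j-1}+\sum_{t\in I_j}(Z_{1t}p_t',\dots,Z_{Kt}p_t').$$
Each $M_j$ removes at most $d$ dimensions, and $Z_t$ is $\mathcal F_{t-q-1}$-measurable.

**Step 3 (Closing segment).** Let $u_t(\beta)=Y_t-X_t\beta$. Let $\widehat\lambda(\beta)$ be the $N\times R$ coefficient matrix from the OLS regression of $u_t(\beta)$ on $A'u_t(\beta)$ over $t\in I_*$. Define
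$$s_j(\beta)=\sum_{t\in I_j}Z_t'\big[u_t(\beta)-\widehat\lambda(\beta)A'u_t(\beta)\big],\qquad G(\beta)=\sum_{j=1}^Js_j(\beta).$$

**Step 4 (Solution).** Let $W_{NT}=(NT)^{-1}\sum_{t\in\mathcal I}Z_t'Z_t$. The estimator $\widehat\beta$ is the root of $G$ obtained by iterating
$$\mathcal T(\beta)=\beta+(NT\,W_{NT})^{-1}G(\beta)$$
from $\widetilde\beta$. If a step is undefined or the iteration does not converge, set $\widehat\beta=0$.

The purpose of Step 2 is the following exact identity.

**Lemma 3.1 (Balance).** *Let $\varphi_t=\Xi p_t$. The matrix $\Xi$ is the same for all $t$, but may depend on the whole sample and on unknown parameters. Then, for each $k$,*
$$\Big\|\sum_{t\in\mathcal I}Z_{kt}\varphi_t'\Big\|_F^2=\sum_{j=1}^J\Big\|\sum_{t\in I_j}Z_{kt}\varphi_t'\Big\|_F^2\le m\Big(\sum_{t\in\mathcal I}\|X_{kt}\|^4\Big)^{1/2}\Big(\sum_{t\in\mathcal I}\|\varphi_t\|^4\Big)^{1/2}.$$

*Proof.* The columns of the sum over blocks $1,\dots,j-1$ lie in the column space of $\mathcal S_{j-1}$. The columns of the sum over block $j$ are orthogonal to that space. Pythagoras' theorem gives the equality. The $j$th term is at most $m\sum_{t\in I_j}\|X_{kt}\|^2\|\varphi_t\|^2$, and the Cauchy–Schwarz inequality gives the bound. ∎

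The cross-product of a regressor with the factor proxies can be of order $T\sqrt N$. For the instruments it is only of order $\sqrt{mNT}$.

**Theorem 3.2 (Consistency).** *Under Assumptions 1–3, the iteration in Step 4 converges wpa1, and $\sqrt{NT}(\widehat\beta-\beta^0)=O_p(1)$.*

## 4 Asymptotic Distribution

### 4.1 Expansion of the Estimator

Define
$$\xi_j=\sum_{t\in I_j}Z_t'e_t,\qquad\Omega_{NT}=\frac1{NT}\sum_{j=1}^J\xi_j\xi_j',\qquad\widehat\Omega=\frac1{NT}\sum_{j=1}^Js_j(\widehat\beta)s_j(\widehat\beta)'.$$

**Theorem 4.1 (Expansion).** *Under Assumptions 1–3,*
$$\sqrt{NT}(\widehat\beta-\beta^0)=W_{NT}^{-1}\frac1{\sqrt{NT}}\sum_{t\in\mathcal I}Z_t'e_t+o_p(1),\qquad\widehat\Omega=\Omega_{NT}+o_p(1).$$

The expansion has no bias term, for the following reason. The error in $\widehat\lambda$ enters $G(\beta^0)$ only through its inner product with a matrix that is balanced by Lemma 3.1 and determined before the closing segment begins. In any such direction, the error in $\widehat\lambda$ is $O_p(L^{-1/2}+\nu^{-1/2})$, however large $N$ is. The part of order $\nu^{-1/2}$ is due to the unknown error covariance. After division by $\sqrt{NT}$, the total effect is $O_p(\sqrt{m/L}+\sqrt{m/\nu})$.

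### 4.2 Limit Distribution

Like MW, we require the Hessian and the score variance to have limits.

**Assumption 4.** $W_{NT}\to_pW$ and $\Omega_{NT}\to_p\Omega$, where $W$ and $\Omega$ are nonrandom and positive definite.

**Theorem 4.2 (Asymptotic Distribution).** *Let Assumptions 1–4 hold, and let $N,T\to\infty$ at any relative rate. Then*
$$\sqrt{NT}(\widehat\beta-\beta^0)\to_d\mathcal N(0,\,W^{-1}\Omega W^{-1}),$$
*and $W_{NT}^{-1}\widehat\Omega W_{NT}^{-1}$ is consistent for the limit variance.*

### 4.3 Comparison with Least Squares

Assumption 4 refers to the constructed instruments. We now derive it from conditions on the data and identify the variance.

**Assumption 5.** We have $X_k=\Gamma_k+V_k$. The $N\times K$ matrix $V_t$ is $\mathcal F_{t-q-1}$-measurable, $\mathbb E\|V_t\|^4\le CN^2$, and
$$\|V_{k[0]}\|^2=o_p(NL),\qquad\sum_{j=1}^J\|V_{k[j]}\|^2=o_p(NT),\qquad\frac1{NT}\sum_{t=1}^TV_t'V_t\to_pW_V,$$
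with $W_V$ nonrandom. In addition, one of the following holds for all $k$:

(a) $\Gamma_k=\lambda g_k'+w_kf'$, where $g_k$ is $T\times R$, $w_k$ is $N\times R$, and $\|w_k\|^2=O_p(N)$.

(b) $\Gamma_k=\Lambda h_k'$, where $\Lambda$ has $r_0\le r$ columns, $\|h_k\|_F^2=O_p(T)$, and $\sum_kh_{k[0]}'h_{k[0]}\ge cL\,\mathbb I_{r_0}$ wpa1.

The spectral norm conditions say that $V$ has no dominant direction, and they require $m\to\infty$. Since $\Gamma_k$ has bounded rank, Assumption 3 then holds if the averages of $V_t'V_t/N$ over $I_0$ and over $\mathcal I$ are bounded away from singularity.

**Theorem 4.3 (Oracle Equivalence).** *Let Assumptions 1–3 and 5 hold, with $L=o(T)$ and $q=o(m)$. Then $W_{NT}\to_pW_V>0$ and*
$$\sqrt{NT}(\widehat\beta-\beta^0)=W_V^{-1}\frac1{\sqrt{NT}}\sum_{t=1}^TV_t'e_t+o_p(1).$$
*Moreover, $\Omega_{NT}=(NT)^{-1}\sum_j\zeta_j\zeta_j'+o_p(1)$, where $\zeta_j=\sum_{t\in I_j}V_t'e_t$. If $q=0$ and (2) holds, then also*
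$$\Omega_{NT}=\frac1{NT}\sum_{t=1}^TV_t'\Sigma_tV_t+o_p(1).$$

In MW's setting, let $\mathcal C$ be their conditioning sigma field and take
$$V_k=X_k-\mathbb E(X_k|\mathcal C)+M_\lambda\mathbb E(X_k|\mathcal C)M_f.$$
Then (a) holds by construction. The expansion in Theorem 4.3 is the one that MW's proof gives for LS once the bias is removed. Hence, when both sets of assumptions hold, $\widehat\beta$ is asymptotically equivalent to their bias-corrected estimator.

**Example 3 (Panel autoregression).** Let $Y_t=\beta^0Y_{t-1}+\lambda f_t+e_t$ with $|\beta^0|<1$, started in the infinite past. Let $\|\lambda\|^2\le CN$ and $\mathbb E\|f_t\|^4\le C$. Let $e_t=\Sigma^{1/2}\eta_t$, where the $\eta_{it}$ are i.i.d., standardized, have finite fourth moment, and are independent of $(\lambda,f)$. Suppose that $\|\Sigma\|\le C$ and $N^{-1}{\rm Tr}(\Sigma^i)\to\tau_i>0$ for $i=1,2$.

Take $V_t=\sum_{s\ge0}(\beta^0)^se_{t-1-s}$ and $w=0$. For $m\to\infty$, Lemma A.1(c) and the triangle inequality give the spectral norm conditions. The variables $V_t'V_t/N$ and $V_t'\Sigma V_t/N$ have variance $O(1/N)$, and their means tend to $\tau_1/(1-(\beta^0)^2)$ and $\tau_2/(1-(\beta^0)^2)$. Thus, under Assumption 2 with $q=0$, $m\to\infty$ and $L=o(T)$,
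$$\sqrt{NT}(\widehat\beta-\beta^0)\to_d\mathcal N\Big(0,\ \big(1-(\beta^0)^2\big)\frac{\tau_2}{\tau_1^2}\Big).$$
For spherical errors the variance is $1-(\beta^0)^2$, that of pooled OLS in a panel with no effects at all.

## 5 The Limits of Bias Correction

In case (b) of Assumption 5, LS also uses the variation in $M_\lambda\Lambda h'M_f$, which $\widehat\beta$ discards. This section shows that using it is incompatible with correct centering when the factors in the regressor are correlated with those in the outcome.

Let $K=1$ and
$$X_t=\Lambda h_t+V_t,\qquad f_t=\Theta h_t+\phi_t,\qquad\phi_t\sim{\rm iid}\ \mathcal N(0,\mathbb I_R),\qquad e_t\sim{\rm iid}\ \mathcal N(0,\Sigma).$$
The entries of $\lambda$, $\Lambda$ and $h_t$ are nonrandom and bounded. The matrix $\Theta$ is fixed and has full column rank, so its pseudoinverse satisfies $\Theta^\dagger\Theta=\mathbb I$. The arrays $V$, $\phi$ and $e$ are independent, and $\|V\|_F^2/(NT)\to_pW_V$.

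Let $\mathbb P_\delta$ be the model with slope $\beta^0=\delta$ and with loadings and error covariance
$$\lambda_\delta=\lambda-\delta\Lambda\Theta^\dagger,\qquad\Sigma_\delta=\mathbb I_N+\lambda\lambda'-\lambda_\delta\lambda_\delta'.$$
Under $\mathbb P_0$ the errors are i.i.d. standard normal. For $|\delta|\le1$, every entry of $\Sigma_\delta-\mathbb I_N$ is at most $C_1|\delta|$ in absolute value, for some constant $C_1\ge1$. Put $\bar\delta=1/(2C_1N)$. For $|\delta|\le\bar\delta$, the absolute row sums of $\Sigma_\delta-\mathbb I_N$ are at most $1/2$. So $\Sigma_\delta$ is a covariance matrix, and the correlations are summable as in Bai (2009).

**Theorem 5.1 (Variance Bound under Unknown Dependence).** *Let $N/T$ be bounded. Let $\delta=a/\sqrt{NT}$, where the constant $a>0$ is small enough that $\delta\le\bar\delta$.*

*(i) Suppose that an estimator satisfies $\sqrt{NT}\,\check\beta\to_d\mathcal N(0,\omega^2)$ under $\mathbb P_0$, with $\omega>0$. Let $\Phi$ be the standard normal distribution function. Then, for every $z$,*
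$$\limsup\ \mathbb P_\delta\Big(\beta^0\le\check\beta+\frac{z\omega}{\sqrt{NT}}\Big)\le\Phi\Big(z-a\big(\omega^{-1}-\sqrt{W_V}\big)\Big).$$
*In particular, $\check\beta$ can be asymptotically median unbiased under $\mathbb P_\delta$ only if $\omega^2W_V\ge1$.*

*(ii) If $V=0$, then the data have the same distribution under all the models $\mathbb P_{\delta'}$ with $|\delta'|\le\bar\delta$.*

*(iii) If the conditions of Theorem 4.3 hold under $\mathbb P_0$ and $\mathbb P_\delta$ with $q=0$ and this $V$, then $\sqrt{NT}(\widehat\beta-\beta^0)\to_d\mathcal N(0,1/W_V)$ under both.*

Parts (i) and (iii) show that $1/W_V$ is the exact bound. Part (ii) applies to low-rank regressors, such as time-invariant variables and policy dummies. No estimator of their coefficient has error $o_p(1/N)$ uniformly, however long the panel.

**Corollary 5.2 (No Bias Correction Exists).** *Take $R=1$, $\lambda_i=1$, $\Lambda_i=(-1)^i$, $h_t=\Theta=1$ and $V_{it}\sim{\rm iid}\ \mathcal N(0,1)$. Let $N/T\to\kappa^2\in(0,\infty)$. Then LS has no asymptotic bias under $\mathbb P_0$. Let $\widehat b$ be any statistic with $\sqrt{NT}\,\widehat b\to_p0$ under $\mathbb P_0$. For $\delta$ as in Theorem 5.1,*
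$$\limsup\ \mathbb P_\delta\big(\widehat\beta_{\rm LS}-\widehat b\ge\beta^0\big)\le\Phi\big(-a(\sqrt{3/2}-1)\big)<\tfrac12 .$$

A consistent bias estimator must be negligible under $\mathbb P_0$, whether it is analytical or based on resampling. The corollary shows that it then fails under $\mathbb P_\delta$. Since $\Sigma_\delta$ depends on $N$, this is a statement about uniform validity over weakly correlated errors.

## 6 Testing and Extension to Endogenous Regressors

For a linear hypothesis $H\beta^0=h$, with $H$ of full row rank, Theorem 4.2 gives
$$NT\,(H\widehat\beta-h)'\big(HW_{NT}^{-1}\widehat\Omega W_{NT}^{-1}H'\big)^{-1}(H\widehat\beta-h)\to_d\chi^2_{{\rm rank}(H)}.$$
The Wald statistic therefore needs no correction.

Now let $X_t$ be endogenous, and let $X_t^{\rm iv}$ be an $N\times n$ matrix of instruments, with $n$ fixed. To test a value $\beta$, let $A$ contain the $R$ leading left singular vectors of $(Y-\beta\cdot X)_{[0]}$. Carry out Steps 2 and 3 with $r=0$, $p_t=A'u_t(\beta)$ and $Z_t=M_jX_t^{\rm iv}$. Define the Anderson–Rubin type statistic
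$$AR(\beta)=G(\beta)'\Big[\sum_js_j(\beta)s_j(\beta)'\Big]^{-1}G(\beta).$$

**Theorem 6.1.** *Let Assumption 1 hold with $X^{\rm iv}$ in place of $X$, and let Assumption 2 hold. Suppose that $\Omega_{NT}$, computed from the instruments built at $\beta^0$, converges in probability to a nonrandom positive definite matrix. Then $AR(\beta^0)\to_d\chi_n^2$.*

Nothing is assumed about $X_t$ or about the strength of the instruments.

## 7 Conclusions

Feedback, heteroscedasticity and weak dependence of unknown form need not bias inference in interactive fixed effect models. Sequentially balanced instruments give a centered normal limit without a restriction on $N/T$. They match bias-corrected LS in standard designs and attain the variance bound in Gaussian designs where LS cannot be corrected.

The theory is asymptotic, and we have not studied finite-sample performance or the best choice of $L$ and $m$. Factors that are inactive in an end segment are not covered. When $T/N\to0$ the lower bound does not apply, and we leave open whether the additional variation used by LS can then be recovered.

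## Appendix

### A Preliminary Lemmas

Write $e_t^\circ=e_t-\bar e_t=\sum_{\ell=0}^qe_{t,\ell}$. By Assumption 1(iii), $\|\bar e\|_F=o_p(1)$. Call a sequence of $N$-vectors $a_t$ *predictable* if $a_t$ is $\mathcal F_{t-q-1}$-measurable.

**Lemma A.1.** *Let Assumption 1 hold, let $a_t$ be predictable, and let $I$ be a nonrandom set of $n$ periods.*

*(a) For $p\in\{2,4\}$, $\ \mathbb E|\sum_{t\in I}a_t'e_t^\circ|^p\le Cn^{p/2-1}\sum_{t\in I}\mathbb E\|a_t\|^p$.*

*(b) If $\sum_t\|a_t\|^2=O_p(b^2)$ for a nonrandom sequence $b$, then*
$$\Big(\sum_ta_t'e_t\Big)^2+\sum_{j=1}^J\Big(\sum_{t\in I_j}a_t'e_t\Big)^2=O_p(b^2).$$
*The same holds with $o_p$ in place of $O_p$.*

*(c) The $N\times n$ matrix $e_I^\circ$ satisfies $\mathbb E\|e_I^\circ\|^4\le C(nN^2+n^2N)$. Hence $\|e_I\|^2=O_p(Nn/\sqrt{\min(N,n)})$.*

*Proof.* (a) For fixed $\ell$, the variables $a_t'e_{t,\ell}$ are martingale differences with respect to $\mathcal F_{t-\ell}$. Burkholder's inequality, Jensen's inequality and Assumption 1(ii) give
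$$\mathbb E\Big|\sum_{t\in I}a_t'e_{t,\ell}\Big|^p\le C\psi_\ell^p\,n^{p/2-1}\sum_{t\in I}\mathbb E\|a_t\|^p.$$
Sum over $\ell$ using Minkowski's inequality.

(b) Replace $a_t$ by $a_t1\{\sum_{s\le t}\|a_s\|^2\le C_0b^2\}$. The new sequence is predictable, and for large $C_0$ it equals the old one with probability arbitrarily close to one. Part (a) with $p=2$ bounds the expectation of the left side, with $e^\circ$ in place of $e$, by $CC_0b^2$. By Cauchy–Schwarz, the same expression with $\bar e$ in place of $e$ is at most $2C_0b^2\|\bar e\|_F^2$. For the last claim, an $o_p(b^2)$ sequence is $O_p(\epsilon^2b^2)$ for some nonrandom $\epsilon\to0$.

(c) Let $E_\ell$ have columns $e_{t,\ell}$, $t\in I$. Assumption 1(ii) gives $\mathbb E\|e_{t,\ell}\|^4\le\psi_\ell^4N^2$. For $s<t$, conditioning on $\mathcal F_{t-\ell-1}$ gives $\mathbb E(e_{s,\ell}'e_{t,\ell})^2\le\psi_\ell^4N$. Therefore
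$$\mathbb E\|E_\ell\|^4\le\mathbb E\|E_\ell'E_\ell\|_F^2\le\psi_\ell^4(nN^2+n^2N).$$
Apply Minkowski's inequality again. ∎

The next lemma follows the rate argument of Moon and Weidner (2015).

**Lemma A.2.** *Under Assumptions 1–3, $\|\widetilde\beta-\beta^0\|=o_p(\sqrt{\nu/N})$ and $\theta:=\|M_AP_\lambda\|=o_p(1)$.*

*Proof.* All matrices in this proof are restricted to $I_0$. Wpa1 the profile LS objective is continuous and, by Assumption 3, coercive. We take a measurable minimizer.

Let $\widetilde\delta=\widetilde\beta-\beta^0$. Let $\Delta$ be the fitted effects matrix minus $\lambda f'$, and let $E=\widetilde\delta\cdot X+\Delta$. Since ${\rm rank}(\Delta)\le2R$, the Eckart–Young theorem and Assumption 3 give $\|E\|_F^2\ge cNL\|\widetilde\delta\|^2$. Since $\|X_k\|_F=O_p(\sqrt{NL})$, it follows that $\|\Delta\|_F\le O_p(1)\|E\|_F$.

Optimality gives $\|e-E\|_F^2\le\|e\|_F^2$. Using Lemma A.1(b) for $\langle e,X_k\rangle$,
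$$\|E\|_F^2\le2\langle e,E\rangle\le\|\widetilde\delta\|\,O_p(\sqrt{NL})+2\sqrt{2R}\,\|e\|\,\|\Delta\|_F\le O_p(1)(1+\|e\|)\|E\|_F.$$
So $\|E\|_F$ and $\|\Delta\|_F$ are $o_p(\sqrt{\nu L})$, which gives the first claim. Finally, $M_A\lambda f'=-M_A\Delta$ and $\sigma_R(\lambda f')\ge\sqrt{c\nu L}$ wpa1. Hence $\theta\le\|\Delta\|/\sqrt{c\nu L}=o_p(1)$. ∎

### B Proof of Consistency and Limiting Distribution (Theorems 3.2, 4.1 and 4.2)

**An exact decomposition.** Let $\mathcal E=\{\theta\le1/2,\ \lambda'\lambda\ge\nu\mathbb I_R\}$. This event belongs to $\mathcal F_L$ and holds wpa1. On $\mathcal E$ define
$$B'=(A'\lambda)^{-1}A',\qquad\Pi=\lambda B',$$
and set both to zero otherwise. If $Q$ is an orthonormal basis for the columns of $\lambda$, then $\sigma_R(A'Q)^2=1-\theta^2$ and $\Pi=Q(A'Q)^{-1}A'$. Also $\|Q'z\|\le\theta\|z\|$ whenever $A'z=0$. Hence
$$\|B\|\le2/\sqrt\nu,\qquad\|\Pi\|\le2,\qquad\|\Pi'Z_{kt}\|\le2\theta\|X_{kt}\|.\tag{B.1}$$

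The identities that follow hold wpa1. Write $\delta=\beta-\beta^0$ and
$$F_t(\beta)=B'u_t(\beta)=f_t+B'(e_t-X_t\delta).$$
Then $u_t(\beta)=\lambda F_t(\beta)+(\mathbb I-\Pi)(e_t-X_t\delta)$.

The vector $F_t(\beta)$ is a nonsingular linear transformation of $A'u_t(\beta)$, so using it as the regressor in Step 3 leaves the fitted values unchanged. Let $F_*(\beta)$ be the $L\times R$ matrix with rows $F_t(\beta)'$, $t\in I_*$, and write $F^\sharp=F(F'F)^{-1}$. The regression coefficient is $\lambda+D(\beta)$, where
$$D(\beta)=(\mathbb I-\Pi)(e-\delta\cdot X)_{[*]}\,F_*(\beta)^\sharp.$$
Put $S_{kj}(\beta)=\sum_{t\in I_j}Z_{kt}F_t(\beta)'$ and $S_k(\beta)=\sum_jS_{kj}(\beta)$. The $k$th component of $s_j(\beta)$ is
$$s_{jk}(\beta)=\sum_{t\in I_j}Z_{kt}'(\mathbb I-\Pi)(e_t-X_t\delta)-\langle S_{kj}(\beta),D(\beta)\rangle.\tag{B.2}$$

By Lemma A.2, we can choose a nonrandom $\epsilon\to0$ such that $\epsilon\sqrt{\nu T}\to\infty$ and, wpa1, $\widetilde\beta$ lies in
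$$\mathbb B=\{\beta:\|\beta-\beta^0\|\le\epsilon\sqrt{\nu/N}\}.$$
Uniformly on $\mathbb B$, Assumption 2(ii) gives $\|(e-\delta\cdot X)_{[*]}\|=o_p(\sqrt{\nu L})$. So $\|F_*(\beta)-f_{[*]}\|=o_p(\sqrt L)$, and
$$\inf_{\beta\in\mathbb B}\sigma_R(F_*(\beta))\ge\tfrac12\sqrt{cL}\quad\text{wpa1}.\tag{B.3}$$

For $t\in\mathcal I\cup I_*$ the columns of $B$ are $\mathcal F_{t-q-1}$-measurable. Lemma A.1(a) gives $\mathbb E\|B'e_t^\circ\|^4\le C/\nu^2$, and therefore
$$\sum_{t\in\mathcal I}\|B'e_t\|^4=O_p(T/\nu^2),\qquad\|e_{[*]}'B\|_F^2=O_p(L/\nu).\tag{B.4}$$

Both $F_t(\beta)$ and $B'X_{lt}$ are linear functions of $p_t$, so Lemma 3.1 applies to them. Write $\partial_l=\partial/\partial\beta_l$. Assumption 1(iv), (B.1) and (B.4) give, uniformly on $\mathbb B$,
$$\|S_k\|_F^2=\sum_j\|S_{kj}\|_F^2=O_p(mNT),\qquad\|\partial_lS_k\|_F^2=\sum_j\|\partial_lS_{kj}\|_F^2=O_p(mN^2T/\nu).\tag{B.5}$$

**Lemma B.1 (Score at the True Parameter).**
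$$G(\beta^0)=\sum_j\xi_j+o_p(\sqrt{NT}),\qquad\sum_j\|s_j(\beta^0)-\xi_j\|^2=o_p(NT).$$

*Proof.* Set $\delta=0$ in (B.2). The vectors $\Pi'Z_{kt}$ are predictable, and $\sum_t\|\Pi'Z_{kt}\|^2=o_p(NT)$ by (B.1). By Lemma A.1(b), the terms $Z_{kt}'\Pi e_t$ are negligible in both statements.

For the terms involving $D=D(\beta^0)$, we claim that every $\mathcal F_{T-L-q}$-measurable matrix $H$ with $N$ rows satisfies
$$\|H'D\|_F\le\|H\|_F\;O_p(L^{-1/2}+\nu^{-1/2}),\tag{B.6}$$
whatever its number of columns. By rescaling, assume $\|H\|_F\le1$. Let $\widetilde H=(\mathbb I-\Pi)'H$, so that $\|\widetilde H\|_F\le3$. Then
$$H'D=\big[\widetilde H'e_{[*]}f_{[*]}+\widetilde H'e_{[*]}e_{[*]}'B\big](F_*'F_*)^{-1}.$$
For $t\in I_*$, each column of $\widetilde H$ is predictable, and so is its product with a component of $f_t$. Applying Lemma A.1(a) entry by entry and summing,
$$\mathbb E\|\widetilde H'e^\circ_{[*]}f_{[*]}\|_F^2\le CL,\qquad\mathbb E\|\widetilde H'e^\circ_{[*]}\|_F^2\le CL.$$
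The corresponding norms with $\bar e$ in place of $e^\circ$ are $o_p(\sqrt L)$. By (B.4), the bracket therefore has Frobenius norm $O_p(\sqrt L+L/\sqrt\nu)$. Together with (B.3), this proves (B.6).

The last block ends no later than period $T-L-q$. So (B.6) applies to $H=S_k(\beta^0)$ and to $H=(S_{k1}(\beta^0),\dots,S_{kJ}(\beta^0))$. Using $|\langle S,D\rangle|\le\sqrt R\,\|S'D\|_F$ and (B.5),
$$\langle S_k,D\rangle^2+\sum_j\langle S_{kj},D\rangle^2=O_p\big(mNT(L^{-1}+\nu^{-1})\big)=o_p(NT).\qquad∎$$

**Lemma B.2 (Derivatives).** *Uniformly on $\mathbb B$,*
$$\frac1{NT}\frac{\partial G}{\partial\beta'}=-W_{NT}+o_p(1),\qquad\sum_j\Big\|\frac{\partial s_j}{\partial\beta'}\Big\|^2=O_p(mN^2T).$$

*Proof.* All bounds below are uniform on $\mathbb B$. By (B.3), $\|F_*^\sharp\|=O_p(L^{-1/2})$, so $\|D\|=o_p(\sqrt\nu)$. We have $\|\partial_lF_*\|=O_p(\sqrt{NL/\nu})$ and
$$\partial_lF^\sharp=M_F(\partial_lF)(F'F)^{-1}-F^\sharp(\partial_lF)'F^\sharp.$$
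Hence $\|\partial_lF_*^\sharp\|=O_p(\sqrt{N/(\nu L)})$. By the product rule,
$$\|\partial_lD\|\le O_p(\sqrt{NL})\,O_p(L^{-1/2})+o_p(\sqrt{\nu L})\,O_p\big(\sqrt{N/(\nu L)}\big)=O_p(\sqrt N).$$
Since $D$ has $R$ columns, the same bounds hold in Frobenius norm. By the equalities in (B.5), both $|\sum_j\partial_l\langle S_{kj},D\rangle|$ and $(\sum_j|\partial_l\langle S_{kj},D\rangle|^2)^{1/2}$ are at most
$$\|\partial_lS_k\|_F\|D\|_F+\|S_k\|_F\|\partial_lD\|_F=O_p(N\sqrt{mT})=o_p(NT).$$

The first term in (B.2) has derivative $-\sum_{t\in I_j}Z_{kt}'(\mathbb I-\Pi)X_{lt}$. Here $Z_{kt}'X_{lt}=Z_{kt}'Z_{lt}$, and $\sum_t|Z_{kt}'\Pi X_{lt}|=o_p(NT)$ by (B.1). This gives the first claim. The sum over $j$ of the squares of these derivatives is at most $Cm\sum_t\|X_t\|^4=O_p(mN^2T)$, which gives the second. ∎

**Proof of Theorems 3.2 and 4.1.** Each $M_j$ removes at most $d$ dimensions. So the Eckart–Young theorem and Assumption 3 give $W_{NT}\ge c\,\mathbb I_K$ wpa1.

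By Lemma B.2, the Lipschitz constant of $\mathcal T$ on $\mathbb B$ is $o_p(1)$. By Lemmas B.1 and A.1(b), $\mathcal T(\beta^0)-\beta^0=O_p((NT)^{-1/2})$. This is of smaller order than the radius of $\mathbb B$, because $\epsilon\sqrt{\nu T}\to\infty$. Thus, wpa1, $\mathcal T$ is a contraction of $\mathbb B$ into itself, and the iteration from $\widetilde\beta$ converges to its unique fixed point there. At that point,
$$\widehat\beta-\beta^0=\mathcal T(\beta^0)-\beta^0+o_p(1)\|\widehat\beta-\beta^0\|.$$
This gives the rate in Theorem 3.2 and, with Lemma B.1, the expansion in Theorem 4.1.

Integrating the second bound of Lemma B.2 along the segment from $\beta^0$ to $\widehat\beta$ gives
$$\sum_j\|s_j(\widehat\beta)-s_j(\beta^0)\|^2=O_p(mN)=o_p(NT).$$
By Lemma B.1, $\sum_j\|s_j(\widehat\beta)-\xi_j\|^2=o_p(NT)$. By Lemma A.1(b), $\sum_j\|\xi_j\|^2=O_p(NT)$. The Cauchy–Schwarz inequality yields $\widehat\Omega=\Omega_{NT}+o_p(1)$. ∎

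**Proof of Theorem 4.2.** Let $\xi_j^\circ=\sum_{t\in I_j}Z_t'e_t^\circ$. Since $\|\bar e\|_F=o_p(1)$, replacing $\xi_j$ by $\xi_j^\circ$ changes $(NT)^{-1/2}\sum_j\xi_j$ and $\Omega_{NT}$ by $o_p(1)$.

For $t\in I_j$ we have $\mathbb E(Z_t'e_t^\circ|\mathcal F_{t-q-1})=0$ and $t-q-1\ge\max I_{j-1}$. So the $\xi_j^\circ$ are martingale differences with respect to $\mathcal F_{\max I_j}$. By Lemma A.1(a),
$$\frac1{(NT)^2}\sum_j\mathbb E\|\xi_j^\circ\|^4\le\frac{Cm}T\to0.$$
By McLeish (1974, Theorem 2.3), the row sums of a martingale difference array converge to $\mathcal N(0,v)$ if the largest term tends to zero in $L^2$ and the sum of squares tends in probability to a constant $v>0$. Applying this to each linear combination gives $(NT)^{-1/2}\sum_j\xi_j\to_d\mathcal N(0,\Omega)$. Theorem 4.1 completes the proof. ∎

### C Proof of Oracle Equivalence (Theorem 4.3)

The main step is to show that
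$$\sum_{t\in\mathcal I}\|Z_t-V_t\|_F^2=o_p(NT).\tag{C.1}$$
In both cases, the projections leave $V$ almost unchanged:
$$\sum_j\|(\mathbb I-M_j)V_{k[j]}\|_F^2\le d\sum_j\|V_{k[j]}\|^2=o_p(NT).\tag{C.2}$$

*Case (a).* The matrices $X_k$, $V_k$ and $w_kf'$ have Frobenius norm $O_p(\sqrt{NT})$, and hence so does $\lambda g_k'$. Thus $\|M_A\lambda g_k'\|_F\le\theta\|\lambda g_k'\|_F=o_p(\sqrt{NT})$. Since $M_j=M_jM_A$, (C.2) gives
$$Z_{k[j]}=V_{k[j]}+M_jw_kf_{[j]}'+E_j,\qquad\sum_j\|E_j\|_F^2=o_p(NT).$$
Take the inner product with $w_kf_{[j]}'$ and sum over $j$:
$$\sum_j\|M_jw_kf_{[j]}'\|_F^2=\Big\langle w_k,\sum_{t\in\mathcal I}Z_{kt}f_t'\Big\rangle-\sum_j\langle V_{k[j]},w_kf_{[j]}'\rangle+o_p(NT).$$
Because $f_t=F_t(\beta^0)-B'e_t$, (B.4) and (B.5) give
$$\Big\|\sum_{t\in\mathcal I}Z_{kt}f_t'\Big\|_F=O_p\big(\sqrt{mNT}+T\sqrt{N/\nu}\big)=o_p(T\sqrt N).$$
So the first term on the right is $o_p(NT)$. Since $w_kf_{[j]}'$ has rank at most $R$, the second term is bounded in absolute value by
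$$\sqrt R\,\Big(\sum_j\|V_{k[j]}\|^2\Big)^{1/2}\|w_kf'\|_F=o_p(NT).$$
This proves (C.1).

*Case (b).* Write $(X_{1[0]},\dots,X_{K[0]})=\mathbf X=\Lambda\mathbf h'+\mathbf V$. Since ${\rm rank}(\Lambda)\le r$, we have $\|M_{A_X}\mathbf X\|=\sigma_{r+1}(\mathbf X)\le\|\mathbf V\|$. Therefore, wpa1,
$$\sqrt{cL}\,\|M_{A_X}\Lambda\|\le\|M_{A_X}\Lambda\mathbf h'\|\le2\|\mathbf V\|=o_p(\sqrt{NL}).$$
It follows that $\|M_{A_X}\Lambda h_k'\|_F^2=o_p(NT)$. With $M_j=M_jM_{A_X}$ and (C.2), this proves (C.1).

*Conclusion.* Only $o(T)$ periods lie outside $\mathcal I$, so $\sum_{t\notin\mathcal I}\|V_t\|_F^2=o_p(NT)$. With (C.1), this gives $W_{NT}\to_pW_V$, and $W_V\ge c\,\mathbb I_K$. The columns of $Z_t1\{t\in\mathcal I\}-V_t$ are predictable. Lemma A.1(b) therefore gives
$$\sum_j\xi_j=\sum_{t=1}^TV_t'e_t+o_p(\sqrt{NT}),\qquad\sum_j\|\xi_j-\zeta_j\|^2=o_p(NT).$$
The expansion now follows from Theorem 4.1, and the first formula for $\Omega_{NT}$ from Cauchy–Schwarz.

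Under (2) with $q=0$, the matrices $\zeta_j\zeta_j'-\sum_{t\in I_j}V_t'\Sigma_tV_t$ are martingale differences in $j$. By Lemma A.1(a) and $\|\Sigma_t\|\le C$, their second moments are at most $Cm^2N^2$. Their sum is thus $O_p(N\sqrt{mT})=o_p(NT)$. The periods outside $\mathcal I$ are again negligible, which gives the second formula. ∎

### D Proofs for Sections 5 and 6

**Proof of Theorem 5.1.** Since $\lambda_\delta\Theta=\lambda\Theta-\delta\Lambda$, under $\mathbb P_\delta$ we have
$$Y_t=\delta V_t+\lambda\Theta h_t+(\lambda_\delta\phi_t+e_t).$$
The terms in parentheses are i.i.d. $\mathcal N(0,\mathbb I_N+\lambda\lambda')$ and independent of $V$, whatever the value of $\delta$. This proves (ii).

For (i), condition on $V$. The laws of $Y$ under $\mathbb P_0$ and $\mathbb P_\delta$ are Gaussian with the same covariance. Their squared Mahalanobis distance is
$$\delta^2\sum_tV_t'(\mathbb I_N+\lambda\lambda')^{-1}V_t\le a^2\|V\|_F^2/(NT).$$
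Fix $b>a\sqrt{W_V}$ and let $\pi(x)=\Phi(\Phi^{-1}(x)+b)$. The Neyman–Pearson lemma gives $\mathbb P_\delta(E|V)\le\pi(\mathbb P_0(E|V))$ for every event $E$ determined by the data and any independent randomization. This holds on a set of values of $V$ whose probability tends to one.

The derivative $\pi'(x)=\exp(-b\Phi^{-1}(x)-b^2/2)$ is decreasing, so $\pi$ is concave. Jensen's inequality then gives
$$\mathbb P_\delta(E)\le\pi(\mathbb P_0(E))+o(1).$$
Take $E=\{\sqrt{NT}\check\beta\ge a-z\omega\}$, for which $\mathbb P_0(E)\to\Phi(z-a/\omega)$, and let $b\downarrow a\sqrt{W_V}$. The statement on median bias is the case $z=0$.

For (iii), take $\mathcal F_t=\sigma(V,f,e_s:s\le t)$. The matrix $\Sigma_\delta-\mathbb I_N$ has rank at most $2R$ and norm at most $1/2$. Hence
$$\Big|\sum_{t\in\mathcal I}V_t'(\Sigma_\delta-\mathbb I_N)V_t\Big|\le R\sum_j\|V_{[j]}\|^2=o_p(NT).$$
The remaining periods contribute $o_p(NT)$. Theorem 4.3 gives $W=\Omega=W_V$ under both laws, and Theorem 4.2 applies. ∎

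**Proof of Corollary 5.2.** Under $\mathbb P_0$ the factor is strong, the regressor is high-rank and strictly exogenous, and the errors are i.i.d. standard normal. In this case the limit theorem in Section 4.2 of MW states that $\sqrt{NT}\,\widehat\beta_{\rm LS}\to_d\mathcal N(0,1/W_{\rm LS})$, where
$$W_{\rm LS}={\rm plim}\,(NT)^{-1}\|M_\lambda XM_f\|_F^2.$$
We have $\Lambda'M_\lambda\Lambda/N\to1$. Since $T^{-1}\sum_tf_t\to_p1$ and $T^{-1}\sum_tf_t^2\to_p2$, also $h'M_fh/T\to_p1/2$. The matrix $V$ contributes $W_V=1$, and the cross term vanishes. So $W_{\rm LS}=3/2$. Apply Theorem 5.1(i) to $\check\beta=\widehat\beta_{\rm LS}-\widehat b$, with $\omega^2=2/3$ and $z=0$. ∎

**Proof of Theorem 6.1.** At $\beta^0$, the procedure depends only on $X^{\rm iv}$ and $u_t=\lambda f_t+e_t$. As in case (b) of Appendix C, $\|M_A\lambda f_{[0]}'\|\le2\|e_{[0]}\|$, so $\theta=o_p(1)$.

The vector $F_t(\beta^0)$ is a linear function of $p_t$. Hence (B.1)–(B.4) and the first part of (B.5) hold at $\beta^0$, with $X^{\rm iv}$ in place of $X$. Lemma B.1 uses only these bounds and Assumptions 1 and 2. That lemma and the central limit argument in the proof of Theorem 4.2 give
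$$(NT)^{-1/2}G(\beta^0)\to_d\mathcal N(0,\Omega),\qquad(NT)^{-1}\sum_js_j(\beta^0)s_j(\beta^0)'\to_p\Omega.\qquad∎$$

## References

Arellano, M., and O. Bover (1995). Another look at the instrumental variable estimation of error-components models. *Journal of Econometrics* 68, 29–51.

Armstrong, T. B., M. Weidner, and A. Zeleneev (2025). Robust estimation and inference in panels with interactive fixed effects. arXiv:2210.06639.

Bai, J. (2009). Panel data models with interactive fixed effects. *Econometrica* 77, 1229–1279.

Bai, J. (2024). Likelihood approach to dynamic panel models with interactive effects. *Journal of Econometrics* 240.

Bai, J., and Y. Liao (2017). Inferences in panel data with interactive effects using large covariance matrices. *Journal of Econometrics* 200, 59–78.

Blackwell, D. (1956). An analog of the minimax theorem for vector payoffs. *Pacific Journal of Mathematics* 6, 1–8.

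*Bootstrap inference for interactive fixed effects models under heteroskedasticity and serial dependence* (2026). arXiv:2612.35935.

Cui, G., M. Norkutė, V. Sarafidis, and T. Yamagata (2022). Two-stage instrumental variable estimation of linear panel data models with interactive effects. *Econometrics Journal* 25, 340–361.

Deshpande, Y., L. Mackey, V. Syrgkanis, and M. Taddy (2018). Accurate inference for adaptive linear models. arXiv:1712.06695.

Driscoll, J. C., and A. C. Kraay (1998). Consistent covariance matrix estimation with spatially dependent panel data. *Review of Economics and Statistics* 80, 549–560.

Hannan, E. J. (1973). Central limit theorems for time series regression. *Zeitschrift für Wahrscheinlichkeitstheorie und verwandte Gebiete* 26, 157–170.

Higgins, A. (2026). Jackknife inference for fixed effects models. arXiv:2602.21903.

Holtz-Eakin, D., W. Newey, and H. S. Rosen (1988). Estimating vector autoregressions with panel data. *Econometrica* 56, 1371–1395.

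Juodis, A., and V. Sarafidis (2022). An incidental parameters free inference approach for panels with common shocks. *Journal of Econometrics* 229, 19–54.

Kuersteiner, G. M., and I. R. Prucha (2020). Dynamic spatial panel models: Networks, common shocks, and sequential exogeneity. *Econometrica* 88, 2109–2146.

Latała, R. (2005). Some estimates of norms of random matrices. *Proceedings of the American Mathematical Society* 133, 1273–1282.

McLeish, D. L. (1974). Dependent central limit theorems and invariance principles. *Annals of Probability* 2, 620–628.

Moon, H. R., and M. Weidner (2015). Linear regression for panel with unknown number of factors as interactive fixed effects. *Econometrica* 83, 1543–1579.

Moon, H. R., and M. Weidner (2017). Dynamic linear panel regression models with interactive fixed effects. *Econometric Theory* 33, 158–195.

Nickell, S. (1981). Biases in dynamic models with fixed effects. *Econometrica* 49, 1417–1426.

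Norkutė, M., V. Sarafidis, T. Yamagata, and G. Cui (2021). Instrumental variable estimation of dynamic linear panel data models with defactored regressors and a multifactor error structure. *Journal of Econometrics* 220, 416–446.

Pesaran, M. H. (2006). Estimation and inference in large heterogeneous panels with a multifactor error structure. *Econometrica* 74, 967–1012.

Zhu, Y. (2019). How well can we learn large factor models without assuming strong factors? Working paper.
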